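# The vacuum determines the Hamiltonian: Markov property and Markov uniqueness for P(φ)₂ at all couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the P(φ)₂ quantum field without cutoffs, for an arbitrary semibounded polynomial. We prove that every regular translation invariant Gibbs state has Nelson's Markov property across every line, and that its vacuum is cyclic for the time-zero fields. The physical Hamiltonian is the unique Markovian extension of the Dirichlet operator of the time-zero measure. The proof combines finite-dimensional approximation, as in Röckner and Sobol, with an energy estimate. It needs neither small coupling, a mass gap, correlation inequalities, nor uniqueness of the Gibbs state.

## 1. The problem and the result

Fix $m>0$ and a real polynomial $P$ bounded below. Let $\mu_0$ be the Gaussian measure on $\mathcal S'(\mathbb R^2)$ with covariance $(-\Delta+m^2)^{-1}$, and put $U_\Lambda=\int_\Lambda{:}P(\phi){:}$. Points of the plane are written $(t,x)$. For closed $A$, let $\mathcal F_A$ be generated by the $\phi(f)$ with $f\in H^{-1}$ supported in $A$.

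**Definition** (cf. [GRS2]). A *regular Gibbs state* is a translation invariant probability measure $\mu$ on $\mathcal S'(\mathbb R^2)$, locally absolutely continuous with respect to $\mu_0$, whose density on $\mathcal F_\Lambda$, for every closed square $\Lambda$,

- has the DLR form $e^{-U_\Lambda}\psi_\Lambda$ with $\psi_\Lambda$ measurable for $\mathcal F_{\partial\Lambda}$, and
- belongs to $L^q(\mu_0)$ for some $q=q(\Lambda)>1$.

Such states exist for every $P$. Section 7 shows that they include the Euclidean measures of the Glimm–Jaffe vacua [GJ] and their limits under a vanishing external field.

Let $\phi_t(h)=\phi(\delta_t\otimes h)$ be the sharp-time field and $\nu$ the law of $\phi_0$. Let $\mathcal D$ consist of the cylinder functions
$$F(\varphi)=f(\varphi(h_1),\dots,\varphi(h_n)),\qquad f\in C_b^\infty,\quad h_i\in C_c^\infty(\mathbb R).$$
Write $DF$ for the $L^2(\mathbb R)$-gradient.

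**Theorem.** *Let $\mu$ be any regular Gibbs state, for any $P$ and $m$.*

**(a)** *For $h\in C_c^\infty$ there is $b_h\in L^2(\nu)$ with $\int\partial_hF\,d\nu=-2\int Fb_h\,d\nu$ for all $F\in\mathcal D$. Hence*
$$LF=\tfrac12\sum_{i,j}\langle h_i,h_j\rangle\partial_{ij}f+\sum_i b_{h_i}\partial_if$$
*is symmetric on $\mathcal D$, and $-L$ has the form $\mathcal E(F)=\frac12\int|DF|^2d\nu$. Let $H_\nu$ be the Friedrichs extension of $-L$.*

**(b)** *For every $\lambda>0$, $(\lambda-L)\mathcal D$ is dense in $L^1(\nu)$. Thus $(L,\mathcal D)$ is $L^1$-unique and Markov unique.*

**(c)** *Under $\mu$, $(\phi_t)$ is a stationary Markov process with semigroup $e^{-tH_\nu}$.*

**(d)** *The measure $\mu$ is Euclidean invariant and reflection positive. Given the field on any line, the fields in the two half-planes are independent. The physical Hilbert space is $L^2(\nu)$ and the physical Hamiltonian is $H_\nu$.*

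In particular, $\nu$ alone determines $\mu$ and the dynamics.

### Previous results and what is new

The theorem answers two classical questions.

*Does the vacuum measure determine the Hamiltonian?* This is the premise of Araki's canonical formalism [Ar]. For weakly coupled P(φ)₂, Albeverio and Høegh-Krohn [AH1] constructed the Dirichlet operator and showed that its form agrees with that of the physical Hamiltonian on cylinder functions. This does not identify the two operators. With a space cutoff, Markov uniqueness was proved by Röckner and Zhang [RZ].

*Does the infinite volume field have Nelson's Markov property [Ne]?* The DLR equations give it only for bounded regions, and even extremal lattice Gibbs states can fail it for unbounded regions [Ke]. It was proved for weak trigonometric interactions [AH2] and for exponential interactions [Gi, Ze]. For polynomial interactions, the best result I know is that of Albeverio, Høegh-Krohn and Zegarliński [AHZ], which gives it for weakly coupled $\phi^4_2$.

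Recent work concerns other settings. Barashkov and Gunaratnam [BG] prove the Markov property for $\phi^4_3$ in finite spatial volume. Nagoji [Na] proves $L^p$-uniqueness for the stochastic quantization generator of $\phi^4_2$ on the plane, a different operator whose drift is explicit and local.

To my knowledge, (b) and the identification of the Hamiltonian with $H_\nu$ are new without cutoffs even at weak coupling. The Markov property and cyclicity are new for general $P$ and general coupling, including critical points and phase coexistence. I do not claim essential self-adjointness of $L$ in $L^2(\nu)$, or the Markov property across unbounded curves other than lines.

### Method

Röckner and Sobol [RS] approximate a Kolmogorov operator by finite-dimensional ones. The error of the approximation is a drift error paired with a gradient. A Lyapunov function controls the drift error uniformly in the dimension, and this gives density of $(\lambda-L)\mathcal D$ in a norm weaker than the one in which the semigroup is wanted.

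We use the same kind of approximation and error term. Our drift is nonlocal and not explicit, and we use an energy estimate, which resembles the integrated Lyapunov estimate in [RS, Lemma A.2]. The analogue of the Lyapunov function is the logarithm of a finite-dimensional wave function. It bounds the total squared drift error by an excess of energy over the ground state (Lemma 3). In one space dimension, a suitable cutoff makes this excess a bounded boundary term (Lemma 5).

The orthogonality relation (9) is in the spirit of Bogachev and Röckner [BR]. That bounded drift errors suffice for uniqueness is an idea I take from Eberle [Eb, Ch. 5]. Entropy was related to the global Markov property on lattices in [GKS].

## 2. Notation and standard facts

Write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of real $L^2(\mathbb R)$, and $\|\cdot\|_r$ for $L^r$ norms of random variables. Put $\mathcal S=\mathcal S(\mathbb R)$ and $\omega=(-\partial_x^2+m^2)^{1/2}$.

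Under $\mu_0$ we have $d\phi_t=-\omega\phi_t\,dt+dW_t$, with $W$ a cylindrical Brownian motion. The time-zero law $\gamma$ is Gaussian with variance
$$c(h)=\langle h,(2\omega)^{-1}h\rangle=\int_0^\infty|e^{-s\omega}h|^2ds.$$
The free Hamiltonian $H_0$ has the form $\frac12\int|DF|^2d\gamma$. Put $\mathsf E(V)=\inf\operatorname{spec}(H_0+V)$.

Let $P_c=e^{-c\partial^2/2}P$ be the Wick ordering of $P$ with variance $c$. Fix an even smooth probability density $\rho$ supported in $[-1,1]$. For $\varepsilon\le1$ put $\rho_{\varepsilon,x}=\varepsilon^{-1}\rho((\cdot-x)/\varepsilon)$ and $\rho_\varepsilon=\rho_{\varepsilon,0}$. For a bounded interval $I$, let
$$V_I^\varepsilon(\varphi)=\int_IP_{c(\rho_\varepsilon)}(\varphi(\rho_{\varepsilon,x}))\,dx.$$

Besides the Feynman–Kac–Nelson formula and the Markov property of $\mu_0$, we use the following published facts.

**(S1)** [SH, Si]. There is $a\in(0,1]$ such that $V_I^\varepsilon$ converges to a limit $V_I$ at rate $O(\varepsilon^a)$ in every $L^p(\gamma)$, $p<\infty$. This holds for any polynomial. For semibounded $P$, the $e^{-V_I^\varepsilon}$ are bounded in every such $L^p$, $e^{-U_\Lambda}\in L^p(\mu_0)$, and $H_0+V_I$ has a unique positive ground state. If $V_j\to V$ in every $L^p$ and the $e^{-V_j}$ are bounded in every $L^p$, then $\mathsf E(V_j)\to\mathsf E(V)$.

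**(S2)** [GRS1]. Put $E_\ell=\mathsf E(V_{[0,\ell]})$. There is $e_*\in\mathbb R$ such that $E_\ell-e_*\ell$ is nonnegative and increases to a finite limit.

**(S3)** [GRS3]. Let $Z_k^D$ be the partition function of a $k\times k$ square with Dirichlet covariance and Dirichlet Wick ordering. Then $k^{-2}\log Z_k^D\to-e_*$.

**(S4)** [Fö]. Suppose the relative entropy $H(\mu'|\mu_0)$ is finite. Then under $\mu'$, for $t\ge0$,
$$d\phi_t=(-\omega\phi_t+v_t)\,dt+dW_t,$$
with $W$ a cylindrical Brownian motion, $v$ adapted, and $\frac12\mathbb E\int_0^\infty|v_t|^2dt\le H(\mu'|\mu_0)$.

The kernel of $e^{-s\omega}$ is $\frac{ms}{\pi r}\mathrm K_1(mr)$, where $r=\sqrt{s^2+y^2}$ and $\mathrm K_1$ is the Bessel function. The off-diagonal kernel of $\omega$ is $-\frac m{\pi r}\mathrm K_1(mr)$, where $r=|y|$. Both are $O(e^{-mr})$ for $r\ge1$.

Now fix a regular Gibbs state $\mu$. Let $(\chi_j)_{j\in\mathbb Z^2}$ be a smooth partition of unity by translates of one bump function. Regularity and Hölder's inequality give, for $r<\infty$,
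$$\|\phi(f)\|_{L^r(\mu)}\le C_r\sum_j\|\chi_jf\|_{H^{-1}}.\tag1$$
So $\phi_t(h)$ is defined for $h\in\mathcal S$ and is continuous in $(t,h)$ in every $L^r(\mu)$.

Put $\bar P=\mathbb EU_\Lambda/|\Lambda|$ and $\bar P_\varepsilon=\mathbb EP_{c(\rho_\varepsilon)}(\phi_0(\rho_\varepsilon))$. By regularity and (S1),
$$|\bar P_\varepsilon-\bar P|\le C\varepsilon^a.\tag2$$
The same holds for each derivative of $P$.

For a stationary field $u$ on $\mathbb R$, define its spectral measure by $\mathbb Eu(h)^2=\int|\hat h|^2dS_u$. Applying (1) to $\phi_0(\rho_{1/N})$ gives
$$S_{\phi_0}([-N,N])\le C\log(2+N).\tag3$$

## 3. A drift of minimal energy

**Lemma 1.** *Let $\Lambda_n=[0,n!]^2$. There are probability measures $\mu_n$ with*
$$\limsup_n|\Lambda_n|^{-1}H(\mu_n|\mu_0)\le e_*-\bar P$$
*such that $\mu_n$, seen from a uniformly random point of $\Lambda_n$, converges weakly to $\mu$.*

*Proof.* Inside $\Lambda=\Lambda_n$, write $\phi=\phi^D+\phi^H$. Here $\phi^H(z)=\phi(\varpi_z)$, and $\varpi_z$ is the harmonic measure on $\partial\Lambda$ for $-\Delta+m^2$. Under $\mu_0$ the two parts are independent and $\phi^D$ is the Dirichlet free field.

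Let $G$ be the free Green function. Since $\varpi_z$ is a subprobability measure and $G*\varpi_z=G(z-\cdot)$ on $\partial\Lambda$,
$$\|\chi_j\varpi_z\|_{H^{-1}}^2\le\sup\{G(z-y):y\in\partial\Lambda\cap\operatorname{supp}\chi_j\}.$$
With $d=\operatorname{dist}(z,\partial\Lambda)$, (1) therefore gives, under both $\mu$ and $\mu_0$,
$$\|\phi^H(z)\|_r\le C_r(1+\log_+(1/d))\,e^{-md/4}.\tag4$$

Take independent $\phi\sim\mu$ and $\phi'\sim\mu_0$. Let $\mu_n$ be the law of $\phi'$ with its Dirichlet part in $\Lambda$ replaced by $\phi^D$. Inside $\Lambda$ this field is $\phi-\phi^H+\phi'^H$. By (4), the averaged measures converge to $\mu$ on compactly supported test functions.

Put $Z^\partial=\mathbb E_{\mu_0}[e^{-U_\Lambda}\mid\mathcal F_{\partial\Lambda}]$. By the DLR equation and convexity of entropy,
$$H(\mu_n|\mu_0)\le-\bar P|\Lambda|-\mathbb E_\mu\log Z^\partial.$$

Fix $k\le n$ and tile $\Lambda$ by $k\times k$ blocks $B$. The Dirichlet free field in $\Lambda$ is the sum of independent Dirichlet fields $\phi^B$ and an independent Gaussian remainder. Averaging over the remainder turns ${:}P(\phi){:}$ on $B$ into
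$$\sum_{j\ge0}\frac1{j!}\,{:}P^{(j)}(\phi^B){:}\;{:}(\phi^H)^j{:},$$
where each factor is Wick ordered with respect to its own Gaussian covariance. Give each $\phi^B$ its interacting Dirichlet law and apply Jensen's inequality. The terms $j=0$ produce $\log Z_k^D$, and Cauchy–Schwarz bounds the others:
$$\log Z^\partial\ge\sum_B\Big(\log Z_k^D-C_k\sum_{j=1}^{\deg P}\|{:}(\phi^H)^j{:}\|_{L^2(B)}\Big).$$
By (4), the total error has $\mu$-expectation at most $C_k|\partial\Lambda|$. Let $n\to\infty$, then $k\to\infty$, and use (S3). This proves the entropy bound.

It remains to prove tightness in $\mathcal S'(\mathbb R^2)$. Under $\mu_0$, the Gaussian quadratic form $\int_\Lambda\phi(f(\cdot-z))^2dz$ has operator norm at most $m^{-2}\|f\|_{L^1}^2$ and trace at most $m^{-2}|\Lambda|\|f\|_{L^2}^2$. The entropy inequality then bounds the averaged second moment of $\phi(f)$ by $C(\|f\|_{L^1}^2+\|f\|_{L^2}^2)$. ∎

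**Lemma 2.** *There is a jointly translation invariant pair $(\phi,v)$, with $\phi\sim\mu$ and $v$ a mean-square continuous random field, such that $\kappa^2:=\mathbb Ev(0,0)^2$ satisfies*
$$\tfrac12\kappa^2+\bar P\le e_*.\tag5$$
*Moreover, in the filtration $\mathcal G_t$ generated by the past of $(\phi,v)$, there is a cylindrical Brownian motion $W$ with*
$$d\phi_t(h)=B_t(h)\,dt+dW_t(h),\qquad B_t(h)=-\phi_t(\omega h)+v_t(h),\qquad h\in\mathcal S.\tag6$$

*Proof.* Apply (S4) to $\mu_n$, extend the drift by zero to $t<0$, and view the pair from a uniformly random point of $\Lambda_n$. By Cauchy–Schwarz, the resulting drift satisfies
$$\mathbb Ev(f)^2\le2|\Lambda_n|^{-1}H(\mu_n|\mu_0)\,\|f\|_{L^1}^2.$$
So the pairs are tight. Take a limit point $(\phi,v)$. It is stationary, and $\mathbb Ev(f)^2\le2(e_*-\bar P)\|f\|_{L^1}^2$. Letting $f$ run through an approximate identity shows that the spectral measure of $v$ has mass at most $2(e_*-\bar P)$. Thus $v$ is mean-square continuous and (5) holds.

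Put $\xi=\partial_t\phi+\omega\phi-v$, a continuous function of the pair. Let $f$ be supported in $\{t>t_1\}$, and let $A$ be a bounded continuous function of finitely many values of $\phi,v$ on test functions supported in $\{t<t_1\}$. Then
$$\mathbb E[Ae^{i\xi(f)}]=\mathbb E[A]\,e^{-\|f\|_{L^2}^2/2}.$$
Indeed, this holds before the limit whenever the shifted starting time is below $t_1$, and that event has probability tending to one. Now set $W_t(h)-W_s(h)=\xi(1_{[s,t]}\otimes h)$. ∎

At this stage $B_0$ may depend on the whole past. For a cylinder function $F$ with $h_i\in\mathcal S$, let $\mathcal LF$ be the random variable given by the formula for $LF(\phi_0)$, with $B_0(h_i)$ in place of $b_{h_i}$. Itô's formula and stationarity give $\mathbb E\,\mathcal LF=0$.

## 4. Finite-dimensional approximations

Call a contraction $T$ of $L^2(\mathbb R)$ *admissible* if it maps $\mathcal S$ continuously into itself and
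$$w=T^*v_0+[\omega,T^*]\phi_0$$
is an $L^2(\mathbb R)$-valued random variable with $\mathbb E|w|^2<\infty$. The definition of $w$ means that $\langle w,h\rangle=B_0(Th)+\phi_0(T\omega h)$ for $h\in\mathcal S$. Put
$$c_T(h)=\int_0^\infty|Te^{-s\omega}h|^2ds\le c(h).$$

An *approximation* consists of an admissible $T$, a number $\theta\in(0,1)$, and a finite-dimensional space $K\subset\mathcal S$. Let $\zeta$ be a centred Gaussian field with variance $c-\theta^2c_T$, independent of $(\phi,v)$. Write $\mathbb E_\zeta$ for integration over $\zeta$, and set
$$\tilde\phi(h)=\theta\phi_0(Th)+\zeta(h).$$
Define $K$-valued random variables $X$ and $\beta$ by requiring, for $h\in K$,
$$\langle X,h\rangle=\tilde\phi(h),\qquad\langle\beta,h\rangle=\theta B_0(Th)-\zeta(\omega h)=\theta\langle w,h\rangle-\tilde\phi(\omega h).\tag7$$

The Gaussian part $\zeta_K$ of $X$ has a nondegenerate covariance $\Sigma$, because $\theta<1$. So $X$ has a smooth positive density $p$, and $\nabla\log p(X)=-\mathbb E[\Sigma^{-1}\zeta_K\mid X]$ is square integrable. Define the approximating operator and the *drift error* by
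$$b_K=\tfrac12\nabla\log p,\qquad L_K=\tfrac12\Delta+\langle b_K,\nabla\rangle,\qquad R=\beta-b_K(X).$$

For $f\in C_c^\infty(K)$, define the cylinder function $Jf(\phi_0)=\mathbb E_\zeta f(X)$. The formula for the variance of $\zeta$ gives
$$\mathbb E[\zeta(\omega h)\zeta(g)+\zeta(h)\zeta(\omega g)]=\langle h,g\rangle-\theta^2\langle Th,Tg\rangle.$$
Gaussian integration by parts then yields
$$\mathcal LJf=\mathbb E_\zeta\big[\tfrac12\Delta f(X)+\langle\beta,\nabla f(X)\rangle\big]=\mathbb E_\zeta\big[L_Kf(X)+\langle R,\nabla f(X)\rangle\big].\tag8$$
This is the counterpart of the identity behind [RS, (4.5)]. Since $\mathbb E\,\mathcal LJf=0$ and $\mathbb EL_Kf(X)=0$,
$$\mathbb E\langle R,\nabla f(X)\rangle=0.\tag9$$
Truncating first the values and then the support extends (9) to all smooth $f$ with $\nabla f(X)\in L^2$.

Define the *energy* of $T$ on an interval $I$ by
$$\mathcal C_I(T)=\tfrac12\mathbb E|w|^2+\liminf_{\varepsilon\to0}\int_I\mathbb E\,P_{c_T(\rho_{\varepsilon,x})}\big(\phi_0(T\rho_{\varepsilon,x})\big)\,dx.$$

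**Lemma 3 (Lyapunov estimate).** *Let $T$ be admissible, $K_0\subset\mathcal S$ finite-dimensional, and $\delta>0$. There is an approximation $(T,\theta,K)$ with $\theta>1-\delta$, $K\supset K_0$ and*
$$\tfrac12\mathbb E|R|^2\le\mathcal C_I(T)-e_*|I|+\delta.$$
*In particular, $\mathcal C_I(T)\ge e_*|I|$.*

*Proof.* **Step 1: the Lyapunov function.** Let $Q$ be the orthogonal projection onto $K$, and $\omega_K=(Q\omega^{-1}|_K)^{-1}$. The marginal of $\gamma$ on $K$ has density $\gamma_K(y)\propto e^{-\langle y,\omega_Ky\rangle}$. Put $\Psi=(p/\gamma_K)^{1/2}$. Then
$$\beta+\omega_KX=R+\nabla\log\Psi(X).$$
Applying (9) to $\log\Psi$ gives
$$\mathbb E|R|^2=\mathbb E|\beta+\omega_KX|^2-\int|\nabla\Psi|^2\gamma_K\,dy.$$

Regard $\Psi$ as a unit vector in $L^2(\gamma)$. Let $V$ be a semibounded polynomial in the variables $\varphi(h)$, $h\in K$. The variational principle gives
$$\tfrac12\int|\nabla\Psi|^2\gamma_K\,dy+\mathbb EV(\tilde\phi)\ge\mathsf E(V).$$
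Hence
$$\tfrac12\mathbb E|R|^2\le\tfrac12\mathbb E|\beta+\omega_KX|^2+\mathbb EV(\tilde\phi)-\mathsf E(V).\tag{10}$$

**Step 2: the potential.** We have $\mathbb E_\zeta P_{c(h)}(\tilde\phi(h))=P_{\theta^2c_T(h)}(\theta\phi_0(Th))$. Choose, in this order, a small $\varepsilon$ along a sequence realizing the liminf, a fine Riemann sum $V$ for $V_I^\varepsilon$, and $\theta$ close to one. For fixed $\varepsilon$ the Riemann sums are uniformly bounded below and converge in every $L^p(\gamma)$. By (S1) and (S2), we can therefore arrange that
$$\mathbb EV(\tilde\phi)-\mathsf E(V)\le\mathcal C_I(T)-\tfrac12\mathbb E|w|^2-e_*|I|+\delta/2.\tag{11}$$
Enlarge $K_0$ to contain the test functions occurring in $V$.

By (7), for an orthonormal basis $(e_i)$ of $K$,
$$\beta+\omega_KX=\theta Qw+\sum_i\tilde\phi(\omega_Ke_i-\omega e_i)\,e_i.\tag{12}$$
By (10) and (11), it suffices to make the last sum arbitrarily small in $L^2$ by the choice of $K\supset K_0$.

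**Step 3: bounding the sum.** Apply (6) to the time-dependent test function $Te^{t\omega}g$, $t\le0$, which tends to zero in $\mathcal S$ as $t\to-\infty$. The resulting drift at time $t$ has the law of $\langle w,e^{t\omega}g\rangle$. Therefore
$$\|\phi_0(Tg)\|_2\le\big(m^{-1}(\mathbb E|w|^2)^{1/2}+(2m)^{-1/2}\big)|g|.$$
It follows that $\|\tilde\phi(g)\|_2\le C_T|g|$, with $C_T$ independent of $K$.

Put $\tau(K)=\|(1-Q)\omega Q\|_{HS}$. For $e\in K$ let $y=\omega e-\omega_Ke$. Then $(1-Q)y=(1-Q)\omega e$ and $\omega^{-1}y\perp K$. For $k\in K$ this gives
$$\langle y,k\rangle=\langle\omega^{-1}y,(1-Q)\omega k\rangle,$$
so $|Qy|\le\tau(K)|y|/m$. If $\tau(K)\le m/2$, we get $|y|\le2|(1-Q)\omega e|$. The sum in (12) then has $L^2$ norm at most $2C_T\tau(K)$.

**Step 4: making $\tau(K)$ small.** This is the Weyl–von Neumann construction. Let $K_0'=1_{[m,N]}(\omega)K_0$, and let $M$ be the difference of the projections onto $K_0$ and $K_0'$. For large $N$, $\|\omega M\|_{HS}$ is as small as we wish.

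Split $[m,N]$ into $n$ equal intervals $A$, and put $K'=\bigoplus_A1_A(\omega)K_0\supset K_0'$. On each summand $\omega$ is within $N/n$ of a scalar, so $\tau(K')^2\le N^2\dim K_0/n$. The sum $K''=K_0\oplus(K'\ominus K_0')$ is orthogonal, and
$$\tau(K'')\le\tau(K')+2\|\omega M\|_{HS}.$$
Finally, approximate a basis of the second summand by Schwartz functions in the graph norm of $\omega$. ∎

## 5. A cutoff with bounded excess energy

A cutoff in position alone is not sufficient, because $[\omega,\chi]\phi_0$ is logarithmically divergent in $L^2$ even for smooth $\chi$. We will remove higher frequencies more slowly and farther from $I$.

Let $I$ have length $\ell\ge1$. Put $d(x)=\operatorname{dist}(x,I)$ and $d'(x)=\operatorname{dist}(x,I^c)$. Constants in this section do not depend on $I$.

Choose $\sigma\in C_c^\infty((1,4))$ with $\sum_{j\in\mathbb Z}\sigma(2^{-j}r)^2=1$ for $r>0$. Set
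$$\sigma_j(x)=\sigma(2^{-j}d(x))\quad(j\ge1),\qquad\chi=1-\sum_{j\ge1}\sigma_j^2.$$
Then $\chi=1$ on $\{d\le2\}$ and $\chi=0$ on $\{d\ge4\}$. Each $\sigma_j$ is a sum of two rescaled bumps, so
$$\|\sigma_j\|_{H^1}^2\le C2^j,\qquad\|\sigma_j'\|_{H^1}^2\le C2^{-j},\qquad\|\widehat{\sigma_j'}\|_{L^1}\le C2^{-j}.\tag{13}$$
The kernel bound for $e^{-s\omega}$ gives
$$\int_0^\infty|1_{\{d\ge2\}}e^{-s\omega}\rho_{\varepsilon,x}|^2ds\le Ce^{-md'(x)},\qquad x\in I,\ \varepsilon\le1.\tag{14}$$

The symbol $\omega(k)$ is 1-Lipschitz. So for $g\in C_c^\infty$ and a stationary field $u$,
$$\mathbb E|\widehat{gu}(q)|^2=\int|\hat g(q-k)|^2S_u(dk),\qquad\mathbb E\big|\widehat{[\omega,g]u}(q)\big|^2\le\int|\widehat{g'}(q-k)|^2S_u(dk).\tag{15}$$
For the same reason, $[\omega,g]$ has operator norm at most $\|\widehat{g'}\|_{L^1}$.

We first show that minimality of the energy forces some regularity of $v$.

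**Lemma 4.** *For $N\ge1$, $S_{v_0}(\{|k|\ge N\})\le CN^{-a}$.*

*Proof.* Put $\eta=1/N$, let $\Pi$ be convolution with $\rho_\eta$, and take $T=\Pi\chi$. Then $w=\chi\Pi v_0+[\omega,\chi]\Pi\phi_0$. By (15), the second term has mean square norm at most $C_\eta$. So $T$ is admissible, and
$$\mathbb E|w|^2\le\ell\int|\hat\rho(\eta k)|^2S_{v_0}(dk)+C_\eta\sqrt\ell.$$

For $x\in I$ we have $T\rho_{\varepsilon,x}=\Pi\rho_{\varepsilon,x}$, which tends to $\rho_{\eta,x}$ in $\mathcal S$ as $\varepsilon\to0$. By (14),
$$\big|c_T(\rho_{\varepsilon,x})^{1/2}-c(\Pi\rho_\varepsilon)^{1/2}\big|\le Ce^{-md'(x)/2}.$$
The potential term of $\mathcal C_I(T)$ is therefore at most $\ell\bar P_\eta+C_\eta$.

Divide $\mathcal C_I(T)\ge e_*\ell$ by $\ell$ and let $\ell\to\infty$:
$$e_*\le\tfrac12\int|\hat\rho(\eta k)|^2S_{v_0}(dk)+\bar P_\eta.$$
Comparing with (5) and using (2), we obtain
$$\int\big(1-|\hat\rho(\eta k)|^2\big)S_{v_0}(dk)\le C\eta^a.$$
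Since $\sup_{|k|\ge1}|\hat\rho(k)|<1$, the claim follows. ∎

Let $N_j=4^{j/a}$, let $\Pi_j$ be the projection onto frequencies $|k|\le N_j$, and define
$$T_I=1-\sum_{j\ge1}\sigma_j\Pi_j\sigma_j.$$

**Lemma 5.** *$T_I$ is admissible and $\mathcal C_I(T_I)\le e_*\ell+C$.*

*Proof.* Write $T=T_I$. It is self-adjoint, and $0\le1-T\le1_{\{d\ge2\}}$. It maps $\mathcal S$ continuously into itself, because each $\Pi_j$ contracts all Sobolev norms and $\sigma_j$ is supported in $\{2^j\le d\le2^{j+2}\}$. It fixes functions supported in $\{d\le2\}$. Since $1-T^2\le2(1-T)$,
$$0\le c(g)-c_T(g)\le2\int_0^\infty|1_{\{d\ge2\}}e^{-s\omega}g|^2ds.\tag{16}$$

*Kinetic term.* We have $w=\chi v_0+\sum_j(w_j^1-w_j^2-w_j^3)$, where
$$w_j^1=\sigma_j(1-\Pi_j)\sigma_jv_0,\qquad w_j^2=\sigma_j\Pi_j[\omega,\sigma_j]\phi_0,\qquad w_j^3=[\omega,\sigma_j]\Pi_j\sigma_j\phi_0.$$
By (15),
$$\mathbb E|w_j^1|^2\le\int|\hat\sigma_j(r)|^2S_{v_0}(\{k:|k+r|>N_j\})\,dr.$$
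Use Lemma 4 where $|r|\le N_j/2$, and bound the measure by $4\kappa^2r^2/N_j^2$ elsewhere. This gives
$$\mathbb E|w_j^1|^2\le C\|\sigma_j\|_{H^1}^2N_j^{-a}\le C2^{-j}.$$

By (3), (13) and (15),
$$\mathbb E|w_j^2|^2\le C\int|\widehat{\sigma_j'}(r)|^2\log(2+N_j+|r|)\,dr\le Cj2^{-j}.$$
In the same way,
$$\mathbb E|\Pi_j\sigma_j\phi_0|^2\le Cj2^j.\tag{17}$$
Since $[\omega,\sigma_j]$ has norm at most $C2^{-j}$, also $\mathbb E|w_j^3|^2\le Cj2^{-j}$. The square roots of these bounds are summable. Hence $T$ is admissible and $\mathbb E|w-\chi v_0|^2\le C$. In particular $\mathbb E\int_{I^c}w^2\le C$.

On $I$ all the $\sigma_j$ vanish, so there
$$w-v_0=-\sum_j\omega\sigma_j\Pi_j\sigma_j\phi_0.$$
The kernel bound for $\omega$ and (17) give, for $x\in I$,
$$\|w(x)-v_0(x)\|_2\le C\sum_je^{-m(2^j+d'(x))}(j2^j)^{1/2}\le Ce^{-md'(x)}.$$
Consequently
$$\mathbb E|w|^2\le\int_I\big(\kappa+Ce^{-md'(x)}\big)^2dx+C\le\kappa^2\ell+C.$$

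*Potential term.* For $x\in I$ we have $T\rho_{\varepsilon,x}=\rho_{\varepsilon,x}$. By (14) and (16), $s:=c(\rho_\varepsilon)-c_T(\rho_{\varepsilon,x})$ lies in $[0,Ce^{-md'(x)}]$. Expand
$$P_{c-s}=\sum_{k\ge0}\frac{(s/2)^k}{k!}\,P_c^{(2k)}$$
and use (2) for $P$ and its derivatives. The potential term is at most $\ell\bar P+C$.

Adding the two bounds and using (5) proves the lemma. ∎

Lemmas 3 and 5 give the dimension-free estimate we need.

**Corollary 6.** *There is a constant $C_*$ with the following property. For every interval $I$ of length at least one, every finite-dimensional $K_0\subset\mathcal S$ and every $\delta\in(0,1)$, there is an approximation $(T_I,\theta,K)$ with $\theta>1-\delta$, $K\supset K_0$ and $\mathbb E|R|^2\le C_*$.*

Along any sequence of such approximations with $I\supset[-n,n]$ and $\theta\to1$, (16) and dominated convergence give, in $L^2$,
$$\zeta(g)\to0\quad(g\in\mathcal S),\qquad\tilde\phi(g)\to\phi_0(g)\quad(g\in C_c^\infty).\tag{18}$$

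## 6. Proof of the Theorem

### (a) The drift depends only on the time-zero field

Fix $F\in\mathcal D$ and $h\in C_c^\infty$ with $|h|=1$. By translation invariance, we may assume that $h$ and the test functions of $F$ are supported in $[0,r]$, with $r\ge1$.

Apply Corollary 6 with $I=[-nr,2nr]$ and $\delta=1/n$. Let $K_0$ contain the translates of all these test functions by $ir$, $0\le i<n$. The translates $h_i$ of $h$ are orthonormal, so Bessel's inequality gives $\mathbb E\langle R,h_i\rangle^2\le C_*/n$ for some $i$.

Translate the approximation back by $ir$. We obtain approximations with $I\supset[-nr,nr]$, with $K$ containing $h$ and the test functions of $F$, and with $\langle R,h\rangle\to0$ in $L^2$. By (7) and (18),
$$\langle b_K(X),h\rangle=\theta B_0(h)-\zeta(\omega h)-\langle R,h\rangle\longrightarrow B_0(h)\quad\text{in }L^2.\tag{19}$$
Applying $\mathbb E_\zeta$ shows that $B_0(h)$ is an $L^2$ limit of functions of $\phi_0$. Thus
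$$B_0(h)=b_h(\phi_0)\quad\text{for some }b_h\in L^2(\nu).\tag{20}$$

Integration by parts on $K$ gives
$$\mathbb E\,\partial_hF(\tilde\phi)=-2\,\mathbb E\big[F(\tilde\phi)\langle b_K(X),h\rangle\big].$$
By (18) and (19), this converges to the identity in (a). It follows that $-\int G\,LF\,d\nu=\mathcal E(F,G)$ on $\mathcal D$. We write $D(\mathcal E)$ for the closure of $\mathcal D$ in the form norm.

The maps $h\mapsto\phi_0(h)$ and $h\mapsto B_0(h)$ are continuous from $\mathcal S$ to $L^2$. So cylinder functions with Schwartz test functions lie in the $L^2$ graph closure of $(L,\mathcal D)$, and $\mathcal LF=LF(\phi_0)$ for them.

### (b) Dense range

Let $u\in L^\infty(\nu)$ annihilate $(\lambda-L)\mathcal D$. By Hahn–Banach, it suffices to show that $u=0$.

Choose a sequence $(g_i)\subset C_c^\infty$ dense in $\mathcal S$. Take approximations from Corollary 6 with $I=[-n,n]$, $\theta\to1$ and $g_1,\dots,g_n\in K$. Put
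$$u_n(X)=\mathbb E[u(\phi_0)\mid X].$$
The function $u_n$ is a ratio of Gaussian convolutions. It is therefore smooth, bounded by $\|u\|_\infty$, and satisfies
$$|\nabla u_n(X)|\le2\|u\|_\infty\,\mathbb E\big[|\Sigma^{-1}\zeta_K|\mid X\big]\in L^2.$$
So $u_n$ is a limit of $C_c^\infty(K)$ functions in $H^1(p\,dy)$.

For $f\in C_c^\infty(K)$, the function $u$ annihilates $(\lambda-L)Jf$. By (8) and integration by parts,
$$\lambda\,\mathbb E[u_nf(X)]+\tfrac12\mathbb E\langle\nabla u_n(X),\nabla f(X)\rangle=\mathbb E\big[u(\phi_0)\langle R,\nabla f(X)\rangle\big].$$
Letting $f\to u_n$ gives
$$\mathbb E|\nabla u_n(X)|^2\le4C_*\|u\|_\infty^2.$$

For $f\in C_c^\infty(K)$ we have $DJf=\theta T\,\mathbb E_\zeta\nabla f(X)$. Hence $\|Jf\|_2\le\|f(X)\|_2$ and $\mathcal E(Jf)\le\frac12\mathbb E|\nabla f(X)|^2$. By closure, the functions $U_n(\phi_0)=\mathbb E_\zeta u_n(X)$ form a bounded sequence in $D(\mathcal E)$.

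Let $F\in\mathcal D$ be based on finitely many $g_i$. For large $n$, $F(\tilde\phi)$ is a function of $X$. By (18),
$$\int U_nF\,d\nu=\mathbb E[u_n(X)F(\tilde\phi)]+o(1)=\mathbb E[u(\phi_0)F(\tilde\phi)]+o(1)\longrightarrow\int uF\,d\nu.$$
So $U_n\to u$ weakly in $L^2(\nu)$, and therefore $u\in D(\mathcal E)$.

The assumption on $u$ now reads $\lambda\int uF\,d\nu+\mathcal E(u,F)=0$ for all $F\in\mathcal D$. Letting $F\to u$ in $D(\mathcal E)$ gives $u=0$.

Thus $\mathcal D$ is a core for the $L^1$ generator of $e^{-tH_\nu}$, which is $L^1$-uniqueness. For any sub-Markovian self-adjoint extension of $L$, the resolvent is bounded in $L^1$ and agrees with $(\lambda+H_\nu)^{-1}$ on $(\lambda-L)\mathcal D$. The two resolvents therefore coincide, which is Markov uniqueness.

### (c) The Markov property

By (6), (20), stationarity and Itô's formula, $F(\phi_t)-\int_0^tLF(\phi_s)\,ds$ is a $\mathcal G_t$-martingale for $F\in\mathcal D$. So for $g=(\lambda-L)F$,
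$$\mathbb E\Big[\int_0^\infty e^{-\lambda t}g(\phi_t)\,dt\ \Big|\ \mathcal G_0\Big]=F(\phi_0)=\big((\lambda+H_\nu)^{-1}g\big)(\phi_0).$$
The outer expressions are continuous in $g\in L^1(\nu)$. By (b), they agree for all $g$ and all $\lambda>0$.

For $g\in\mathcal D$, continuity in $t$ and uniqueness of Laplace transforms give
$$\mathbb E[g(\phi_t)\mid\mathcal G_0]=(e^{-tH_\nu}g)(\phi_0).$$
This extends to all $g\in L^2(\nu)$ by density. With stationarity, it proves (c).

### (d) Symmetry and reconstruction

By (c), the past and the future are independent given $\phi_0$. The semigroup is symmetric, so $\mu$ is invariant under the time reflection $\Theta$. For $A,A'\in L^2(\mu)$ depending on times $t\ge0$, it follows that
$$\mathbb E\big[\overline{\Theta A}\,A'\big]=\int\overline{\mathbb E[A\mid\phi_0]}\;\mathbb E[A'\mid\phi_0]\,d\nu.$$
This proves reflection positivity. It also shows that $A\mapsto\mathbb E[A\mid\phi_0]$ identifies the Osterwalder–Schrader Hilbert space with $L^2(\nu)$. The vacuum becomes the constant $1$, which is cyclic for the bounded functions of $\phi_0$. By (c), time translation becomes $e^{-tH_\nu}$.

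The image of a regular Gibbs state under a Euclidean motion is again a regular Gibbs state. Hence the Markov property and reflection invariance hold for every line. Reflections in lines generate the Euclidean group. ∎

## 7. Regular Gibbs states exist for every P

Let $\mu^\ell$ be the stationary ground state process of $H_0+V_{[0,\ell]}$. Following [GJ], let $\bar\mu^\ell$ be this field seen from a uniformly random point of $[0,\ell]$.

**Proposition 7.** *As $\ell\to\infty$, the measures $\bar\mu^\ell$ have local limit points, and every such limit point is a regular Gibbs state.*

Local $L^q$ bounds of this kind are classical (cf. [FS]); we include a proof. It uses the following combination of hypercontractivity and the checkerboard estimate [GRS2, Si].

**(S5)** For each $s>0$ there is $p<\infty$ with the following property. Let the $G_i$ be measurable in consecutive $s\times s$ squares of a strip of width $s$, and let $F_\pm$ be measurable on the two sides of the strip. Then, under $\mu_0$,
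$$\Big|\mathbb E\Big[F_-F_+\prod_iG_i\Big]\Big|\le\|\bar F_-\|_2\,\|\bar F_+\|_2\prod_i\|G_i\|_p,$$
where $\bar F_\pm$ is the conditional expectation of $F_\pm$ on the adjacent boundary line.

*Proof.* Let $\Lambda=[0,s]\times[y,y+s]\subset\mathbb R\times[0,\ell]$, and put $y'=\ell-y-s$. Let $G\ge0$ be bounded and $\mathcal F_\Lambda$-measurable. Define an operator $A$ on $L^2(\gamma)$ by
$$(f,Ag)=\mathbb E_{\mu_0}\big[f(\phi_0)\,G\,e^{-U_{[0,s]\times[0,\ell]}}\,g(\phi_s)\big].$$
It is bounded, and $\mathbb E_{\mu^\ell}G\le e^{sE_\ell}\|A\|$. Since $A$ preserves positivity and bounded functions are dense,
$$\|A\|=\lim_n\,(1,(AA^*)^n1)^{1/2n}.$$

The scalar product on the right is a free-field expectation with interaction in $[0,2ns]\times[0,\ell]$ and with $2n$ reflected copies of $G$. Apply (S5) to the strip $y\le x\le y+s$. By reflection, $\|\bar F_-\|_2^2$ is the partition function of a $2ns\times2y$ rectangle, so it is at most $e^{-2nsE_{2y}}$. The same holds for $F_+$ with $y'$. Hence
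$$\mathbb E_{\mu^\ell}G\le\exp\big(s(E_\ell-\tfrac12E_{2y}-\tfrac12E_{2y'})\big)\,\|Ge^{-U_\Lambda}\|_{L^p(\mu_0)}.\tag{21}$$
By (S2), the exponential is bounded uniformly in $\ell$ and $y$. By Hölder's inequality, the densities on $\mathcal F_\Lambda$ are then bounded in some $L^q(\mu_0)$ with $q>1$. They have the DLR form by the Markov property of $\mu_0$.

In the average defining $\bar\mu^\ell$, the translates for which $\Lambda$ leaves the strip have weight $O(1/\ell)$. Weak compactness in $L^q$ and a diagonal argument give local limit points. The DLR form is preserved, because it defines a closed linear subspace of $L^q$. Both properties pass to smaller squares of any orientation by conditioning. The limits are translation invariant, and they live on $\mathcal S'(\mathbb R^2)$ by (1). ∎

By (S2) and (21), these limit states satisfy $\mathbb E_\mu G\le e^{e_*s^2}\|Ge^{-U_\Lambda}\|_{L^p(\mu_0)}$. This bound is uniform for the polynomials $P(\phi)-\mathsf h\phi$ with $|\mathsf h|\le1$ when $P$ is nonconstant. The same compactness argument therefore shows that the states selected by $\mathsf h\to0^\pm$ are regular Gibbs states, and the Theorem applies to them too.
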